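\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pk}{\mathbb{P}^k}
\newcommand{\pf}{\mathcal{P}}
\newcommand{\fatou}{\mathcal{F}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\kob}{\mathrm{Kob}}
\newcommand{\reg}{\mathrm{Reg}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\mm}{\mathfrak{m}}

\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{step}{Step}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem*{theoD}{Theorem D}

\title{Fatou components and the derived post-critical set in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Fatou set of an arbitrary endomorphism of $\pk(\C)$ of degree at least 2. Its derived post-critical set is the locus where infinitely many post-critical hypersurfaces accumulate; it is empty exactly for post-critically finite maps. We prove that an orbit in the Fatou set can accumulate on the Julia set only at points of this locus, which therefore contains all limit points of wandering domains. We then classify the Fatou components having a limit point outside of it. This extends to all endomorphisms a theorem of Astorg and of Sun and Zhao on post-critically finite maps. Finally, we construct an endomorphism of $\mathbb{P}^3$ which has a wandering domain although its derived post-critical set is a plane.
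\end{abstract}

\maketitle

\section{Introduction}

Let $f:\pk\to\pk$ be an endomorphism of algebraic degree $d\geq 2$. A \emph{post-critical component} of $f$ is a hypersurface $f^n(C)$, where $n\geq1$ and $C$ is an irreducible component of the critical set. The union of these components is the post-critical set $\pf(f)$, and $f$ is post-critically finite (PCF) if there are finitely many of them.

The Fatou set $\fatou(f)$ of a PCF map is now well understood. After work of Forn\ae ss and Sibony \cite{FS94} and Ueda \cite{U98}, Rong \cite{R} proved for $k=2$ that it consists of super-attracting basins. Astorg \cite[Theorem C]{A} obtained this in any dimension, assuming that the post-critical components are weakly transverse and that their complement is Kobayashi hyperbolic. Sun and Zhao \cite{SZ} recently removed both assumptions. The regularity assumptions in the other two theorems of \cite{A} have been removed as well: PCF maps are PCF all the way down (Dupuy, Levy, Tucker and Wang \cite{DLTW}, see also \cite{SZ}), and the eigenvalues of their cycles are zero or repelling (Le \cite{L}).

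The purpose of this paper is to remove the remaining hypothesis, post-critical finiteness itself.

\begin{defi}
The \emph{derived post-critical set} $\pf'(f)$ is the set of points $y\in\pk$ such that every neighborhood of $y$ meets infinitely many distinct post-critical components.
\end{defi}

This set is closed, and it is empty if and only if $f$ is PCF. For $k=1$ it is the derived set of $\pf(f)$ in the usual sense. For arbitrary endomorphisms, Ueda \cite{U98} related the limit maps of Fatou components and the boundaries of rotation domains to the closure of $\pf(f)$. Such results give no information at the points of $\pf(f)$, which is where Astorg's assumptions are used. Our first result covers every point near which $\pf(f)$ is locally finite, however singular it may be.

\begin{theoA}
Let $f:\pk\to\pk$ be any endomorphism of degree $d\geq2$, and let $z\in\fatou(f)$. Every accumulation point of the orbit of $z$ belongs to $\fatou(f)\cup\pf'(f)$.
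\end{theoA}

In particular, all limit points of a wandering domain lie in $\pf'(f)$. So do those of a non-recurrent periodic component, that is, one in which every orbit tends to the Julia set. The statement on wandering domains is the analogue on $\pk$ of a theorem of Bergweiler, Haruta, Kriete, Meier and Terglane on entire functions \cite{BHKMT}. Wandering domains do exist for $k\geq 2$ by \cite{ABDPR}.

The proof in \cite{SZ} uses a global finite list of subvarieties to produce a periodic limit point, and then studies the dynamics at that point. This reduction is not available when $\pf'(f)\neq\emptyset$. We show instead that, after resolving the singularities of $\pf(f)$, the Fatou set contains a product of thick annuli around the limit point, and that thick annuli can be filled in.

Next we turn to derivatives. An eigenvalue $\lambda$ of a cycle is called attracting if $|\lambda|<1$, neutral if $|\lambda|=1$, and parabolic if it is a root of unity.

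\begin{theoB}
Let $f:\pk\to\pk$ be any endomorphism of degree $d\geq2$, and let $y\notin\pf'(f)$.
\begin{enumerate}
\item There is $c>0$ such that, for all $n\geq1$ and all $z\in f^{-n}(y)$, every non-zero singular value of $Df^n(z)$ is at least $c$.
\item If $y$ is periodic, then it has no parabolic eigenvalue and no non-zero attracting eigenvalue, and the Jordan blocks of its neutral eigenvalues have size one.
\end{enumerate}
\end{theoB}

Item (2) extends \cite[Theorem B(1)]{A} to all endomorphisms. It does not contain Le's exclusion of irrationally neutral eigenvalues for PCF maps. That conclusion fails in our setting, for instance at the center of a quadratic Siegel disk.

Theorems A and B lead to the following classification.

\begin{theoC}
Let $f:\pk\to\pk$ be any endomorphism of degree $d\geq2$. Let $U$ be a Fatou component containing a point whose orbit accumulates at some point outside of $\pf'(f)$. Then $U$ is eventually mapped to a periodic component $V$, of period $m$ say. Set $g=f^m$. There is a holomorphic retraction $\rho$ of $V$ onto a closed connected submanifold $M\subset V$, of dimension $e$, such that:
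\begin{enumerate}
\item $g$ restricts to an automorphism of $M$, the map $\rho$ is a limit of iterates of $g$, and $\dist(g^n(x),g^n(\rho(x)))\to0$ locally uniformly on $V$;
\item $M$ is contained in an irreducible algebraic variety $Z=g(Z)$ of the same dimension $e$;
\item $Z$ is transversally super-attracting: for some $l\geq1$, $Dg^l$ has rank at most $e$ at every point of $Z$;
\item $\overline M\setminus M$ is contained in $\pf'(f)$, and it is non-empty if $e>0$.
\end{enumerate}
\end{theoC}

For $e=0$, $V$ is the immediate basin of a super-attracting periodic point, meaning one with nilpotent differential. For $e=k$, it is a rotation domain. Products of Siegel polynomials with $w\mapsto w^2$ realize every value of $e$. Item (1) is in line with the classification of recurrent components in \cite{FS95,FR}; the main content is in items (2) to (4).

\begin{coro}\label{coro:finite}
Let $\Omega$ be an open set containing $\pf'(f)$. There are finitely many super-attracting cycles whose basins contain every Fatou component $U$ such that $f^n(U)\cap\Omega=\emptyset$ for all $n\geq0$.
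\end{coro}

For a PCF map one can take $\Omega=\emptyset$. This gives back the descriptions of the Fatou set in \cite{A} and \cite{SZ}. An application to polynomial maps which are not PCF is given in Section \ref{sec:poly}.

One might hope for more, namely that there are no wandering domains as soon as $\pf'(f)$ is algebraic, or as soon as the closure of $\pf(f)$ is a countable union of hypersurfaces. Both statements are false.

\begin{theoD}
There is a polynomial map of $\C^3$ which extends to an endomorphism $f$ of $\mathbb{P}^3$ such that $\pf(f)$ is closed, $\pf'(f)$ is the plane at infinity, and $f$ has a wandering Fatou component.
\end{theoD}

We do not decide whether such an example exists in dimension 2.

\subsection*{Outline}
Section 2 collects the lifting lemmas used throughout. Theorems A, B and C are proved in Sections 3, 4 and 5 respectively. Section 6 is devoted to polynomial maps and contains the proof of Theorem D.

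\subsection*{Notations}
We write $\D$ for the unit disk, $\D^*=\D\setminus\{0\}$, and $\HH$ for the right half-plane. Distances and norms on $\pk$ refer to the Fubini--Study metric. The Kobayashi pseudo-distance of $X$ is $\kob_X$, and $\reg(Z)$ is the regular part of $Z$. Convergence of maps is locally uniform. The maps $f$ and $f^m$ have the same Fatou set and the same post-critical components, so $\pf'(f^m)=\pf'(f)$.

\section{Fatou maps and lifts by iterates}

Let $F$ be a homogeneous lift of $f$ to $\C^{k+1}$, and let $G=\lim d^{-n}\log\|F^n\|$ be its Green function. Recall (see \cite{DS}) that $G$ is continuous on $\C^{k+1}\setminus\{0\}$, that $G-\log\|\cdot\|$ is bounded, that $G\circ F=dG$ and $G(tx)=G(x)+\log|t|$, and that $G$ is pluriharmonic above $\fatou(f)$.

\begin{defi}
A holomorphic map $\phi$ from a complex manifold to $\pk$ is a \emph{Fatou map} if it has local lifts $\tilde\phi$ to $\C^{k+1}\setminus\{0\}$ with $G\circ\tilde\phi=0$. A subset of $\pk$ is \emph{small} if it is contained in $\{[1:z],\ \|z\|<1\}$ for some unitary system of homogeneous coordinates.
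\end{defi}

A holomorphic map with values in $\fatou(f)$ is a Fatou map, and if $\phi$ is a Fatou map then so is $f\circ\phi$. The notion and the next lemma are due to Ueda \cite{U98,U08}. We recall the proof because we need a uniform constant.

\begin{lem}\label{lem:ueda}
There is $K\geq1$, depending only on $f$, with the following properties. Let $X$ be a connected complex manifold.
\begin{enumerate}
\item Let $\phi:X\to\pk$ be holomorphic. If $\phi$ is a Fatou map, or if $f^n\circ\phi(X)$ is small for some $n\geq0$, then $\dist(\phi(x),\phi(x'))\leq K\,\kob_X(x,x')$. If moreover $X=\D$, then $\|\phi'(0)\|\leq K$.
\item Let $\phi_j:X\to\pk$ be holomorphic and converge to $\phi$. If the $\phi_j$ are Fatou maps, or if the sets $f^{n_j}\circ\phi_j(X)$ are small with $n_j\to\infty$, then $\phi$ is a Fatou map.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $X$ is a ball. Local lifts with $G\circ\tilde\phi=0$ differ by unimodular constants, so a Fatou map has a global such lift. If $f^n\circ\phi(X)$ is small, then $f^n\circ\phi$ has a lift $s$ with $1\leq\|s\|\leq2$. Any lift $\tilde\phi$ satisfies $F^n\circ\tilde\phi=\exp(h)s$ with $h$ holomorphic. Multiplying $\tilde\phi$ by $\exp(-h/d^n)$, we obtain $F^n\circ\tilde\phi=s$, so $|G\circ\tilde\phi|\leq Cd^{-n}$ with $C$ depending only on $F$.

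In both cases $\|\tilde\phi\|$ lies between two positive constants depending only on $F$. Cauchy's estimate gives (1) for $X=\D$, and hence for any $X$. Montel's theorem applied to the lifts gives (2).
\end{proof}

In particular, if $\phi$ is a Fatou map, then $(f^n\circ\phi)$ is a normal family.

\begin{defi}
A pair $(B,\Delta)$ is \emph{admissible} if $B$ is a small open ball, $\Delta$ is an algebraic hypersurface, and $\pf(f)\cap B\subset\Delta$.
\end{defi}

A point lies outside of $\pf'(f)$ if and only if it lies in $B$ for some admissible pair. We may always enlarge $\Delta$. Every iterate $f^n$ is an unbranched covering over $B\setminus\Delta$.

By Hironaka's theorem \cite{H}, $\Delta$ has a \emph{resolution}. This is a birational morphism $\sigma:Y\to\pk$, with $Y$ smooth and projective, which is an isomorphism over $\pk\setminus\Delta$, and such that $E=\sigma^{-1}(\Delta)$ is a simple normal crossing divisor. Given a subvariety of $\Delta$, we may also require that its ideal becomes locally principal on $Y$.

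A \emph{stratum} is a connected component of the set of points of $Y$ lying on exactly a given collection (possibly empty) of components of $E$. There are finitely many strata, and they are smooth, irreducible and quasi-projective. An \emph{adapted chart} at $q\in\sigma^{-1}(B)$ is a system of coordinates $(x,w)\in\D^a\times\D^b$ centered at $q$, whose domain is mapped into $B$ by $\sigma$, and in which $E=\{w_1\cdots w_b=0\}$. In such a chart the stratum of $q$ is $\{w=0\}$.

The map $(x,\zeta)\mapsto\sigma(x,\exp(-\zeta))$, with the exponential taken coordinatewise, sends the simply connected manifold $\D^a\times\HH^b$ into $B\setminus\Delta$. So for every $n$, and every $z$ with $f^n(z)=\sigma(x^0,\exp(-\zeta^0))$, there is a holomorphic map $\Psi:\D^a\times\HH^b\to\pk$ such that
\begin{equation}\label{eq:lift}
\Psi(x^0,\zeta^0)=z,\qquad f^n\circ\Psi(x,\zeta)=\sigma(x,\exp(-\zeta)).
\end{equation}
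By Lemma \ref{lem:ueda}, $\Psi$ is $K$-Lipschitz for the Kobayashi distance.

The first item of the next lemma is the argument of \cite[Section 2.2]{SZ}, which in turn extends Step 2 in the proof of \cite[Theorem C]{A}.

\begin{lem}\label{lem:parallel}
Let $h=\lim f^{n_j}$ on a Fatou component $U$, with $n_j\to\infty$. Suppose that $z_j\to z\in U$ and $f^{n_j}(z_j)=\sigma(q_j)$, where the points $q_j\notin E$ converge to a point $(x^0,0)$ of an adapted chart. Then:
\begin{enumerate}
\item near $x^0$ we have $\sigma(\cdot,0)=h\circ\psi$ for some holomorphic map $\psi$ with values in $U$;
\item $\sigma(\cdot,0):\D^a\to\pk$ is a Fatou map.
\end{enumerate}
\end{lem}

\begin{proof}
Write $q_j=(x_j,\exp(-\zeta_j))$, let $\Psi_j$ be the lift \eqref{eq:lift} through $z_j$, and set $\psi_j=\Psi_j(\cdot,\zeta_j)$. By Lemma \ref{lem:ueda}, a subsequence of $(\psi_j)$ converges to a Fatou map $\psi$ with $\psi(x^0)=z$. Since $f^{n_j}\circ\psi_j\to\sigma(\cdot,0)$, we get (1).

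The Fatou maps $f^{n_j}\circ\psi$ form a normal family, and they converge to $\sigma(\cdot,0)$ near $x^0$. By the identity principle they converge to it on $\D^a$, which gives (2).
\end{proof}

\section{Limit points of orbits in the Fatou set}

The following lemma says that the Julia set is uniformly perfect along holomorphic disks. It is modelled on the uniform perfectness of Julia sets of rational maps \cite{MR}. Continuation across punctures was studied by Ueda \cite{U08}.

\begin{lem}\label{lem:fill}
There are $\delta>0$ and $R>1$, depending only on $f$, with the following property. Let $r>0$, and let $\phi$ be a holomorphic map to $\pk$ defined near the closed disk $\{|t|\leq Rr\}$. Assume that the image of this disk has diameter less than $\delta$, and that $\phi(t)\in\fatou(f)$ for $r/R\leq|t|\leq Rr$. Then $\phi(t)\in\fatou(f)$ for all $|t|\leq r$.

In particular, if $\phi:\D\to\pk$ is holomorphic and $\phi(\D^*)\subset\fatou(f)$, then $\phi(0)\in\fatou(f)$.
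\end{lem}

\begin{proof}
Choose $\delta_0$ so that every ball of radius $2\delta_0$ is small, and so that on such a ball the Fubini--Study distance and the Euclidean distance of the affine chart centered at its center agree up to a factor 2. By the maximum principle, if a closed holomorphic disk has diameter at most $\delta_0$, then its diameter is at most 4 times that of its boundary.

Let $L\geq1$ be a Lipschitz constant for $f$, and set $\delta=\delta_0/L$. Choose $R$ so that the unit circle has hyperbolic length less than $\delta/(4K)$ in the annulus $\{1/R<|t|<R\}$.

By Lemma \ref{lem:ueda}, the image of $\{|t|=r\}$ under $f^n\circ\phi$ has diameter less than $\delta/4$ for every $n$. We claim that
\begin{equation}\label{eq:diam}
\mathrm{diam}\ f^n\circ\phi(\{|t|\leq r\})<\delta\quad\text{for all }n\geq0.
\end{equation}
This holds for $n=0$. If it holds for $n$, then the next image has diameter less than $\delta_0$. Its diameter is then less than $4\cdot\delta/4$, which proves the claim.

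The hypotheses, and hence \eqref{eq:diam}, remain true for $A\circ\phi$ when $A$ is an automorphism of $\pk$ close to the identity. The iterates are equicontinuous at $\phi(r)\in\fatou(f)$. So for $A$ close enough to the identity, and for $|t_0|\leq r$,
$$\dist\big(f^n(A\phi(t_0)),f^n(\phi(r))\big)<\tfrac32\delta\quad\text{for all }n.$$
The points $A\phi(t_0)$ fill a neighborhood of $\phi(t_0)$. Each $f^n$ thus maps this fixed neighborhood into a ball of radius $\frac32\delta$. After extracting so that the centers converge, Montel's theorem applies, and $\phi(t_0)\in\fatou(f)$.

The last assertion follows by taking $r$ small.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $U$ be the Fatou component of $z$. Suppose that $f^{n_j}(z)\to y\notin\pf'(f)$. Choose an admissible pair $(B,\Delta)$ with $y\in B$, and a resolution $\sigma$.

Since $f^{-n_j}(\Delta)$ is nowhere dense, there are points $z_j\to z$ with $f^{n_j}(z_j)\notin\Delta$ and $f^{n_j}(z_j)\to y$. After extraction, $q_j=\sigma^{-1}(f^{n_j}(z_j))$ converges to some $q\in\sigma^{-1}(y)$. Take an adapted chart at $q$ whose image under $\sigma$ has diameter less than $\delta$, and write $q_j=(x_j,\exp(-\zeta_j))$. Then $x_j\to0$, and $\mathrm{Re}\,\zeta_{j,i}\to+\infty$ for $1\leq i\leq b$. Let $\Psi_j$ be the lift \eqref{eq:lift} through $z_j$, and let
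$$Q_j=\{\zeta\in\C^b,\ |\zeta_i-\zeta_{j,i}|\leq\log R+\pi\text{ for all }i\}.$$

In $\HH$, a disk of fixed Euclidean radius whose center has real part tending to infinity has hyperbolic diameter tending to $0$. So the Kobayashi distance in $\D^a\times\HH^b$ from $(x_j,\zeta_j)$ to the points of $\{0\}\times Q_j$ tends uniformly to $0$. Since the $\Psi_j$ are $K$-Lipschitz and $z_j\to z$, we can fix $j$ such that $\Psi_j(\{0\}\times Q_j)\subset U$.

Set $r_i=|\exp(-\zeta_{j,i})|$ and $A_i=\{r_i/R\leq|t|\leq Rr_i\}\subset\D^*$. The image of $Q_j$ under $\zeta\mapsto\exp(-\zeta)$ contains $A_1\times\dots\times A_b$. Therefore
$$\sigma(\{0\}\times A_1\times\dots\times A_b)\subset f^{n_j}(U)\subset\fatou(f).$$

We now fill in the annuli one at a time. Assume that $\sigma(0,w)\in\fatou(f)$ whenever $w_1=\dots=w_{i-1}=0$ and $w_l\in A_l$ for all $l\geq i$. Fix $w_l\in A_l$ for $l>i$, and apply Lemma \ref{lem:fill} in the variable $w_i$. We obtain the same statement with $i+1$ in place of $i$. After $b$ steps (none if $b=0$), we get $y=\sigma(0,0)\in\fatou(f)$.
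\end{proof}

\section{Derivatives outside of the derived post-critical set}

Fix $y\notin\pf'(f)$ and an admissible pair with $y\in B\cap\Delta$. Use affine coordinates on $B$ centered at $y$, and choose a resolution $\sigma$ on which the ideal of $y$ is locally principal. Then $\sigma^{-1}(y)$ is a union of components of $E$, hence of strata.

For each $q\in\sigma^{-1}(y)$, fix an adapted chart at $q$. In this chart
$$\sigma(x,w)=w_1^{\beta_1}\cdots w_b^{\beta_b}\,\theta(x,w),$$
where $\theta$ is holomorphic with values in $\C^k\setminus\{0\}$. The integers $\beta_i\geq0$ depend only on the corresponding components of $E$. Set $\theta_q=\theta(0,0)\in T_y\pk$.

Arcs which lift through iterates are also used by Sun and Zhao, at periodic points of PCF maps \cite[Section 3]{SZ}. We need the following version.

\begin{lem}\label{lem:arcs}
Let $f^n(z)=y$, and let $u\neq0$ be in the image of $Df^n(z)$. There is a stratum $S\subset\sigma^{-1}(y)$ such that:
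\begin{enumerate}
\item $u\in\C\theta_q$ for some $q\in S$;
\item for every $q\in S$, there is a holomorphic map $\phi:\D\to\pk$ with $\phi(0)=z$, $f^n\circ\phi(\D)\subset B$ and $Df^n(z)\cdot\phi'(0)=\theta_q$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a holomorphic germ $\alpha:(\C,0)\to(\pk,z)$ with $(f^n\circ\alpha)'(0)=u$. By changing its second order term, we can ensure that $f^n\circ\alpha$ is not contained in $\Delta$. Then $f^n\circ\alpha=\sigma\circ\gamma_0$ for a germ $\gamma_0$ through some $q_0\in\sigma^{-1}(y)$.

Let $S$ be the stratum of $q_0$. Let $m=(m_1,\dots,m_b)$, with $m_i\geq1$, be the orders of contact of $\gamma_0$ with the components of $E$ containing $S$. Since $u\neq0$, we have $\sum m_i\beta_i=1$ and $u\in\C\theta_{q_0}$. This proves (1).

Say that a germ $\gamma:(\C,0)\to Y$ has \emph{type $m$} if $\gamma(0)\in S$ and its orders of contact are the $m_i$. Say that it is \emph{liftable} if $\sigma\circ\gamma=f^n\circ\phi$ for a holomorphic germ $\phi$ with $\phi(0)=z$. We claim that all germs of type $m$ are liftable. Since $\gamma_0$ is liftable and $S$ is connected, it is enough to show that, in an adapted chart at a point of $S$, either all germs of type $m$ are liftable or none is.

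Let $O=\D^a\times(\D^*)^b$, and consider the finite covering
$$\{(\omega,v)\in O\times\pk,\ \sigma(\omega)=f^n(v)\}\longrightarrow O.$$
Each connected component $X$ of it corresponds to a subgroup $\Gamma_X$ of $\pi_1(O)=\mathbb{Z}^b$. For $s,\varepsilon\in(0,1)$, the part of $X$ above $(s\D)^a\times(\varepsilon\D^*)^b$ is connected. Moreover $\sigma(x,0)=y$ for all $x$, and $f^{-n}(y)$ is finite. Hence there is a single point $z_X\in f^{-n}(y)$ such that $v\to z_X$ on $X$ whenever $\omega$ tends to a point of $\{w=0\}$.

On a small punctured disk, a germ of type $m$ represents the class $m\in\mathbb{Z}^b$. So it lifts to $X$ if and only if $m\in\Gamma_X$. In that case the $v$-coordinate of the lift extends holomorphically to $0$, with value $z_X$. Thus the germ is liftable if and only if some component $X$ satisfies $m\in\Gamma_X$ and $z_X=z$. This condition does not depend on the germ, which proves the claim.

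Now let $q\in S$, and let $\gamma(t)=(0,t^{m_1},\dots,t^{m_b})$ in the chart at $q$. By the claim, there is a component $X$ with $m\in\Gamma_X$ and $z_X=z$. So $\gamma$ lifts to $X$ on all of $\D^*$. This gives $\phi:\D\to\pk$ with $\phi(0)=z$ and $f^n\circ\phi(t)=\sigma(\gamma(t))=t\,\theta(\gamma(t))$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
For each of the finitely many strata $S\subset\sigma^{-1}(y)$, fix a basis of the span of $\{\theta_q,\ q\in S\}$ consisting of vectors $\theta_q$. Let $u\neq0$ be in the image of $Df^n(z)$, and let $S$ be given by Lemma \ref{lem:arcs}. Then $u$ is a combination of the basis vectors of $S$, with coefficients $O(\|u\|)$. By Lemmas \ref{lem:arcs} and \ref{lem:ueda}, each of these vectors has a preimage under $Df^n(z)$ of norm at most $K$. So $u$ has a preimage of norm at most $C\|u\|$, with $C$ independent of $n$, $z$ and $u$. This proves (1).

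For (2), replace $f$ by an iterate so that $f(y)=y$. Let $A=Df(y)$, and let $T^+$ be the image of $A^k$, so that $T_y\pk=T^+\oplus\ker A^k$. For $n\geq k$, the image of $A^n$ is $T^+$. If $A^nv=u$, then the component of $v$ in $T^+$ is $(A|_{T^+})^{-n}u$. By (1), the maps $(A|_{T^+})^{-n}$ are therefore bounded. This rules out non-zero attracting eigenvalues, and non-trivial Jordan blocks for neutral ones.

It remains to rule out parabolic eigenvalues. Passing to an iterate, suppose that $1$ is an eigenvalue of $A$. Let $\mm$ be the maximal ideal of the local ring $\mathcal{O}_y$, let $r\geq1$, and let $T$ be the operator $\xi\mapsto\xi\circ f$ on $\mm/\mm^{r+1}$. We claim that $\ker(T-1)^2=\ker(T-1)$.

Otherwise there are polynomials $\xi$ and $\eta\neq0$ of degree at most $r$, vanishing at $y$, with
$$\xi\circ f\equiv\xi+\eta,\qquad\eta\circ f\equiv\eta\pmod{\mm^{r+1}}.$$
The lowest homogeneous part $\eta_s$ of $\eta$ satisfies $\eta_s\circ A=\eta_s$. So there is $u\in T^+$ with $\eta_s(u)\neq0$. Apply Lemma \ref{lem:arcs} to $u$, with $z=y$, for each $n\geq k$. The same stratum $S$ occurs for infinitely many $n$. Fix $q\in S$ with $u\in\C\theta_q$, and for these $n$ let $\phi_n$ be the disk given by item (2) of that lemma. Then
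$$\xi\circ f^n\circ\phi_n\equiv\xi\circ\phi_n+n\,\eta\circ\phi_n\pmod{t^{r+1}}.$$
The coefficient of $t^s$ in $\eta\circ\phi_n$ is $\eta_s(\phi_n'(0))=\eta_s(A^n\phi_n'(0))=\eta_s(\theta_q)$, a non-zero constant. On the other hand $f^n\circ\phi_n$ maps $\D$ into $B$, and by Lemma \ref{lem:ueda} the $\phi_n$ map a fixed neighborhood of $0$ into $B$. So the coefficients of $t^s$ in $\xi\circ f^n\circ\phi_n$ and in $\xi\circ\phi_n$ are bounded. This contradiction proves the claim.

The equivariant surjection $\mm/\mm^{r+1}\to\mm/\mm^2$ is surjective on generalized eigenspaces. By the claim, there is therefore a system of local coordinates $(\xi_1,\dots,\xi_k)$ at $y$ with $\xi_1\circ f-\xi_1\in\mm^{r+1}$. The ideal $I$ generated by the $\xi_i\circ f-\xi_i$ does not depend on the coordinates. It is contained in $I'+\mm^{r+1}$, where $I'$ is generated by $k-1$ elements of $\mm$. The ring $\mathcal{O}_y/I'$ has positive Krull dimension, so $\dim_\C\mathcal{O}_y/I\geq r+1$. As $r$ is arbitrary, $y$ is not an isolated fixed point. This is impossible, since $f$ has finitely many fixed points \cite{DS}.
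\end{proof}

\section{Fatou components with a limit point outside of $\pf'(f)$}

\begin{proof}[Proof of Theorem C]
Let $z\in U$ and $f^{n_j}(z)\to y\notin\pf'(f)$. By Theorem A, $y$ lies in a Fatou component $V$. Then $f^{n_j}(U)=V$ for all large $j$, so $V$ is periodic. Replacing $f$ by $g$, and $z$ by a point of its orbit, we may assume that $f(V)=V$ and $z\in V$.

\begin{step}
There is a limit map $\rho=\lim f^{l_j}$ on $V$, with $l_j\to\infty$, such that $\rho(y)=y$ and
\begin{equation}\label{eq:idem}
f^{l_j}\circ\rho\to\rho\quad\text{on }V.
\end{equation}
Let $e$ be the maximal rank of $\rho$. The set $M=\{x\in V,\ \rho(x)=x\}=\rho(V)\cap V$ is a closed submanifold of $V$ of pure dimension $e$, and $f$ restricts to an automorphism of $M$. For each $p\in M$,
\begin{equation}\label{eq:back}
p_j:=(f|_M)^{-l_j}(p)\to p.
\end{equation}
\end{step}

\begin{proof}
Let $\mathcal{H}$ be the compact set of those limits of sequences $f^{a_i}|_V$, with $a_i\to\infty$, which fix $y$. It is non-empty: we may assume that $n_{j+1}-n_j\to\infty$, and
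$$\kob_V(f^{n_{j+1}-n_j}(y),y)\leq\kob_V(y,f^{n_j}(z))+\kob_V(f^{n_{j+1}}(z),y)\to0.$$

By Lemma \ref{lem:ueda}, Kobayashi balls of small radius centered at $y$ are relatively compact in $V$. Fix such a ball $N$. Since $f$ does not increase $\kob_V$, every element of $\mathcal{H}$ maps $N$ into $N$. By normality and the identity principle, the composition on $N$ of two elements of $\mathcal{H}$ extends to a unique element of $\mathcal{H}$. So $\mathcal{H}$ is a compact topological semigroup, and it contains an idempotent $\rho=\lim f^{l_j}$.

The map $\rho$ is a Fatou map, so the family $(f^{l_j}\circ\rho)$ is normal on $V$. It converges to $\rho$ on $N$, and \eqref{eq:idem} follows. In particular $\rho\circ\rho=\rho$ on $\rho^{-1}(V)$. Near a fixed point, a holomorphic retraction is conjugate to a linear projection \cite{C}. Hence $M$ is a closed submanifold of pure dimension $e$.

Since $\rho\circ f=f\circ\rho$, we have $f(M)\subset M$. The self-maps $f^{l_j}$ of $M$ converge to the identity, so $f|_M$ is injective. By Rouch\'e's theorem, each $p\in M$ has, for large $j$, a preimage $p_j\in M$ under $f^{l_j}$, with $p_j\to p$. So $f|_M$ is also surjective, and \eqref{eq:back} holds.
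\end{proof}

\begin{step}\label{step:alg}
The Zariski closure $Z$ of $\rho(V)$ is irreducible of dimension $e$, and $f(Z)=Z$.
\end{step}

\begin{proof}
Irreducibility follows from the connectedness of $V$, and invariance from $f(\rho(V))=\rho(V)$. Clearly $\dim Z\geq e$.

Take any admissible pair with $y\in B$, and any resolution. Let $x\in\rho^{-1}(B)$. Choose $z_j\to x$ with $f^{l_j}(z_j)\notin\Delta$. After extraction, $\sigma^{-1}(f^{l_j}(z_j))$ converges to a point $q\in\sigma^{-1}(\rho(x))$, which lies in some stratum $S$. By Lemma \ref{lem:parallel}(1), $\sigma|_S$ has rank at most $e$ on an open subset of $S$. So the Zariski closure of $\sigma(S)$ has dimension at most $e$.

As there are finitely many strata, $\rho$ maps the non-empty open set $\rho^{-1}(B)$ into an algebraic set of dimension at most $e$. By the identity principle, it maps all of $V$ into that set.
\end{proof}

\begin{step}\label{step:rank}
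There is $l\geq1$ such that, for all $n\geq l$, $Df^n$ has rank at most $e$ at every point of $Z$.
\end{step}

\begin{proof}
Let $p\in M\setminus\pf'(f)$; such points form a non-empty open subset of $M$. By \eqref{eq:back}, $Df^{l_j}(p_j)$ converges to $D\rho(p)$, which has rank $e$. By Theorem B(1), the non-zero singular values of $Df^{l_j}(p_j)$ are bounded away from $0$. So $Df^{l_j}(p_j)$ has rank $e$ for large $j$.

Let $X_l=\{x\in M,\ \mathrm{rank}\,Df^l(x)\leq e\}$. We have shown that the closed subsets $f^l(X_l)$ of $M$, for $l\geq 1$, cover $M\setminus\pf'(f)$. By Baire's theorem, some $X_l$ has non-empty interior in $M$. It is then Zariski dense in $Z$. So $Df^l$ has rank at most $e$ on $Z$, and the chain rule gives the same for $n\geq l$.
\end{proof}

\begin{step}\label{step:bulge}
Let $W$ be an open subset of $\reg(Z)$. Assume that the inclusion $W\to\pk$ is a Fatou map, and that $f^{l_j}$ converges to the identity on $W$. Then $W\subset\fatou(f)$.
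\end{step}

\begin{proof}
Fix $p\in W$. Take coordinates $(u,v)\in\C^e\times\C^{k-e}$ on a ball $O$ centered at $p$, such that $W_0:=Z\cap O=\{v=0\}$ is relatively compact in $W$. Set $\pr(u,v)=(u,0)$. In this step we use a Hermitian metric on $\pk$ whose distance is Euclidean on $O$, shrinking $O$ if necessary. Let
$$\dist_\infty(x,x')=\sup_{n\geq0}\dist(f^n(x),f^n(x')).$$
The map $f$ does not increase $\dist_\infty$. By Lemma \ref{lem:ueda}, there is $L$ such that $\dist_\infty\leq L\,\dist$ on $W_0$. Fix $\varepsilon>0$ with $B(p,3\varepsilon)\subset O$.

We first show that $p$ returns near itself with bounded gaps. Let $X\subset W_0$ be the intersection of the closure of the orbit of $p$ with $\overline B(p,\varepsilon)$. Given $x\in X$, choose $n_0$ with $f^{n_0}(p)\in W_0$ and $\dist_\infty(x,f^{n_0}(p))<\varepsilon/2$. Since $f^{l_j}(p)\to p$, we have $f^{l_j-n_0}(x)\in B(p,\varepsilon)$ for large $j$. By compactness, there is a finite set $\Lambda$ of integers $n\geq l$ such that each point of $X$ is mapped into $X$ by some $f^n$ with $n\in\Lambda$. So there are times $0=t_0<t_1<\dots$ with $t_{i+1}-t_i\in\Lambda$ and $y_i:=f^{t_i}(p)\in X$. Set $f_i=f^{t_{i+1}-t_i}$.

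Choose $\eta\in(0,\varepsilon)$ such that $f_i(B(y_i,\eta))\subset B(p,2\varepsilon)$ for all $i$. At a point $x\in Z\cap B(y_i,\eta)$, the map $Df_i(x)$ is injective on $T_xZ$, because $Df^{l_j}(x)$ is for large $j$. By Step \ref{step:rank}, its image is therefore exactly $T_{f_i(x)}Z$. So $v\circ f_i$ and its differential vanish along $Z\cap B(y_i,\eta)$. Since $\Lambda$ is finite, there is a constant $C\geq1$ such that, for all $i$ and all $x\in B(y_i,\eta)$,
\begin{equation}\label{eq:quad}
\|v(f_i(x))\|\leq C\|v(x)\|^2,\qquad\dist(f_i(x),f_i(\pr\,x))\leq C\|v(x)\|.
\end{equation}

Let $x$ be close to $p$, and set $x_i=f^{t_i}(x)$. Suppose that $x_h\in B(y_h,\eta)$ for all $h\leq i$. For $h\leq i+1$, put $v_h=\|v(x_h)\|$ and $D_h=\dist_\infty(\pr\,x_h,y_h)$. If $Cv_0\leq1/2$, then \eqref{eq:quad} gives $v_h\leq2^{-h}v_0$. For $h\leq i$, the points $\pr\,x_{h+1}$ and $f_h(\pr\,x_h)$ lie in $W_0$, at distance at most $v_{h+1}+Cv_h$ from each other. Hence
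$$D_{h+1}\leq D_h+L(v_{h+1}+Cv_h).$$
Summing these inequalities, we get $\dist(x_{i+1},y_{i+1})\leq v_{i+1}+D_{i+1}\leq C'\dist(x,p)$, with $C'$ independent of $i$ and $x$.

If $x$ is close enough to $p$, this bound is less than $\eta$, so by induction it holds for all $i$. Since the gaps $t_{i+1}-t_i$ are bounded, there is $C''$ with $\dist(f^n(x),f^n(p))\leq C''\dist(x,p)$ for all $n$. Montel's theorem gives $p\in\fatou(f)$.
\end{proof}

\begin{step}
We have $\rho(V)=M$, and $\dist(f^n(x),f^n(\rho(x)))\to0$ on $V$.
\end{step}

\begin{proof}
Let $V^\circ$ be the set of $x\in V$ such that $\rho(x)\in\reg(Z)$ and $D\rho(x)$ has rank $e$. It is the complement of a proper analytic subset of $V$. If $x\in V^\circ$, then $\rho$ has a holomorphic section over a neighborhood $W$ of $\rho(x)$ in $Z$. Since $\rho$ is a Fatou map satisfying \eqref{eq:idem}, Step \ref{step:bulge} applies to $W$. So $\rho(V^\circ)\subset\fatou(f)$.

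Every $x\in V$ is the center of a holomorphic disk which lies in $V^\circ$ except perhaps at its center. By Lemma \ref{lem:fill}, $\rho(x)\in\fatou(f)$. Since $\rho(V)$ is connected and contains $y$, it is contained in $V$. So $\rho(V)=M$, and $M$ is connected.

Let $h=\lim f^{a_i}$ on $V$, with $a_i\to\infty$. Write $a_i=b_i+l_{j(i)}$ with $b_i\geq0$ and $j(i)\to\infty$, and extract so that $f^{b_i}\to h'$ on $V$. Then $h=h'\circ\rho$, so $h=h\circ\rho$. This holds for every limit map $h$, and the last assertion follows by normality.
\end{proof}

\begin{step}
We have $\overline M\setminus M\subset\pf'(f)$, and $\overline M\neq M$ if $e>0$.
\end{step}

\begin{proof}
We may assume that $e>0$. Let $(B,\Delta)$ be an admissible pair. Since $M$ is closed in $V$ and $\overline V\cap\fatou(f)=V$, the inclusion will follow if we prove that $\overline M\cap B\subset\fatou(f)$.

We can choose the resolution so that some stratum $S$ is mapped by $\sigma$ onto a Zariski dense subset of $Z$. If $Z=\pk$, take $S=Y\setminus E$. Otherwise enlarge $\Delta$ so that it contains $Z$, and make the ideal of $Z$ locally principal; then $\sigma^{-1}(Z)$ is a union of components of $E$, one of which dominates $Z$. There is a dense Zariski open set $Z^\circ\subset\reg(Z)$ each point of which is the image of a point of $S$ where $\sigma:S\to Z$ is a submersion.

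Suppose first that $p\in\overline M\cap B\cap Z^\circ$. Take an adapted chart at such a point of $S$ above $p$. The map $\sigma(\cdot,0)$ has a holomorphic section over a connected neighborhood $W$ of $p$ in $Z^\circ$. Choose $p'=\sigma(x^0,0)\in M\cap W$, and let $p'_j\to p'$ be as in \eqref{eq:back}.

The map $f^{l_j}$ is open and sends $p'_j$ to $p'$. So we can find $z_j\to p'$ and $q_j\to(x^0,0)$ with $q_j\notin E$ and $f^{l_j}(z_j)=\sigma(q_j)$. By Lemma \ref{lem:parallel}(2), $\sigma(\cdot,0)$ is a Fatou map, and hence so is the inclusion of $W$. The family $(f^{l_j}|_W)$ is then normal. It converges to the identity on the non-empty open subset $M\cap W$, and therefore on $W$. By Step \ref{step:bulge}, $p\in\fatou(f)$, so $p\in M$.

Thus $M\cap B\cap Z^\circ$ is open and closed in $B\cap Z^\circ$. Now let $p\in\overline M\cap B$ be arbitrary, and let $\nu:\widetilde Z\to Z$ be a desingularization. Since $M\cap Z^\circ$ is dense in $M$, some point $\tilde p\in\nu^{-1}(p)$ lies in the closure of $\nu^{-1}(M\cap Z^\circ)$. Let $N'\subset\nu^{-1}(B)$ be a coordinate ball around $\tilde p$. The set $N'\cap\nu^{-1}(Z^\circ)$ is the complement in $N'$ of a proper analytic subset, so it is connected. Its image meets $M$, and is therefore contained in $M$. Choose a holomorphic disk centered at $\tilde p$ which lies in this set except perhaps at its center. Lemma \ref{lem:fill}, applied to its image under $\nu$, gives $p\in\fatou(f)$.

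Finally, if $\overline M=M$, then $M$ is a compact analytic set of dimension $e$, so $M=Z$. Then $f:Z\to Z$ is injective. But this map has topological degree $d^e>1$ by \cite[Lemma 1.48]{DS}, a contradiction.
\end{proof}

These six steps prove Theorem C.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:finite}]
Let $U$ be a Fatou component whose forward images avoid $\Omega$. Its orbits accumulate in the compact set $\pk\setminus\Omega$, which is disjoint from $\pf'(f)$. So Theorem C applies, and $\overline M\subset\pk\setminus\Omega$. By item (4), $e=0$. By items (1) and (3), $M$ is a super-attracting periodic point $y$ which attracts $V$.

Cover $\pk\setminus\Omega$ by finitely many balls $B$ belonging to admissible pairs, and fix a resolution for each pair. These pairs are admissible for every iterate of $f$. If $y\in B$, the proof of Step \ref{step:alg} shows that $\{y\}=\sigma(S)$ for some stratum $S$ of the corresponding resolution. This leaves finitely many possibilities for $y$.
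\end{proof}

\section{The case of polynomial maps}\label{sec:poly}

Let $f$ be a polynomial map of $\C^k$ which extends to an endomorphism of $\pk$ of degree $d\geq 2$. Let $\mathcal{K}$ be the compact set of points of $\C^k$ with bounded orbit. Its complement in $\pk$ is the basin of the attracting hyperplane at infinity $H$, and its interior is a union of Fatou components.

\begin{coro}
If every critical component which meets $\mathcal{K}$ is preperiodic, then the interior of $\mathcal{K}$ is empty or a finite union of basins of super-attracting cycles.
\end{coro}

\begin{proof}
Each of the other critical components is a compact subset of the basin of $H$, so its images converge uniformly to $H$. Hence $\pf'(f)\subset H$. Apply Corollary \ref{coro:finite} with $\Omega=\pk\setminus\mathcal{K}$.
\end{proof}

This applies for example to $(z,w)\mapsto(z^3,\,w^3+(z+a)w^2)$ with $|a|$ large. The critical lines $z=0$ and $w=0$ are invariant, and the critical line $3w+2(z+a)=0$ does not meet $\mathcal{K}$. This map is not PCF.

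We now construct the example of Theorem D. We place the map of \cite{ABDPR} on the plane at infinity, and we show that its wandering domain thickens in $\mathbb{P}^3$. The thickening argument, which compares the speed of attraction with the contraction of balls, follows an idea of Lilov \cite{Li}.

\begin{proof}[Proof of Theorem D]
Let
$$p(z)=z+z^2+az^3,\qquad q(w)=w-w^2+w^3,\qquad g(z,w)=\Big(p(z)+\frac{\pi^2}{4}w,\ q(w)\Big).$$
By \cite[Proposition B and Section 1]{ABDPR}, there are values of $a$ arbitrarily close to $1$, and a non-empty open subset of $\C^2$, with the following properties. On this open set the iterates of $g$ are locally bounded, their second coordinates tend to $0$, and $g^{n^2}\to(\xi,0)$, where $\xi$ lies in the parabolic basin of $p$ and is not preperiodic. Fix such an $a\neq0,1/3$.

We use the supremum norm on $\C^2$. Passing to a forward image of this open set, we obtain a closed ball $W=\overline B(\omega_*,2r_1)$ and a sequence $n_j\to\infty$ such that $g^{n_j}\to(\xi,0)$ uniformly on $W$, and such that all the sets $g^n(W)$ lie in a compact set $X\subset\{|w|\leq1/10\}$.

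Since $a\neq1/3$, no equation $p=t$ has a triple root. So for $z$ and $t$ bounded, at least one root of $p=t$ is at a definite distance from $z$. The product of the distances from $z$ to the three roots is $|p(z)-t|/|a|$. Hence another root is within $O(|p(z)-t|^{1/2})$ of $z$. Moreover $q'$ does not vanish for $|w|\leq1/10$. Solving first for the second coordinate and then for the first, we find $c,r_0\in(0,1)$ such that $g(B(\omega,r))\supset B(g(\omega),cr^2)$ for $\omega\in X$ and $r\leq r_0$. By induction,
\begin{equation}\label{eq:balls}
g^n(B(\omega,r))\supset B\big(g^n(\omega),(cr)^{2^n}\big)\qquad(\omega\in W,\ r\leq r_0).
\end{equation}
We may assume that $r_1\leq r_0$.

Let $h(z,w,t)=(t^3g(z/t,w/t),\,t^3)$. This is a homogeneous cubic map of $\C^3$ with $h^{-1}(0)=\{0\}$, so $\|h(x)\|\geq2\lambda^2\|x\|^3$ for some $\lambda>0$. Its critical set $\mathcal{C}$ is a cone, and $h(\mathcal{C})$ is a closed cone different from $\C^3$. Choose $v$ with $\dist(-v,h(\mathcal{C}))=1$, and set
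$$f(x)=h(x)+sv.$$
This map extends to an endomorphism of $\mathbb{P}^3$ whose restriction to $H$ is $g$. Its critical set is $H\cup\overline{\mathcal{C}}$, and the points of $f(\mathcal{C})$ have norm at least $s$. Fix $s>0$ so large that
\begin{equation}\label{eq:escape}
\|f(x)\|\geq\lambda^2\|x\|^3\geq2\|x\|\quad\text{whenever }\|x\|\geq s.
\end{equation}

Then $f^n(\mathcal{C})\subset\{\|x\|\geq2^{n-1}s\}$. So $\pf(f)$ is closed, it has infinitely many components, and $\pf'(f)\subset H$. A line meeting $H$ in a single point intersects each surface $f^n(\overline{\mathcal{C}})$, and the intersection points tend to that point of $H$. Hence $\pf'(f)=H$.

For $x=(z,w,t)$ with $t\neq0$, write $[x]=(z/t,w/t)$. Let $O$ be a ball in $\C^3$ on which $[x]\in B(\omega_*,r_1)$ and $\|x\|>T$, where $T$ is large. Let $x\in O$ and $x_n=f^n(x)$. By \eqref{eq:escape}, $\lambda\|x_n\|\geq(\lambda T)^{3^n}$. If $[x_n]\in X$, then the last coordinate of $x_n$ is comparable to $\|x_n\|$, so
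$$\big\|[x_{n+1}]-g([x_n])\big\|\leq C\|x_n\|^{-3}$$
with $C$ independent of $n$, $x$ and of $T$ large. Since $3^n$ grows faster than $n2^n$, we can choose $T$ so that
$$C\|x_n\|^{-3}<\big(c\,r_12^{-n-1}\big)^{2^{n+1}}\quad\text{for all }n\geq0.$$

We now construct points $\omega_n\in W$ with $[x_n]=g^n(\omega_n)$, starting from $\omega_0=[x]$. Given $\omega_n$, we have $[x_n]\in X$. The two previous inequalities and \eqref{eq:balls} then provide $\omega_{n+1}\in B(\omega_n,2^{-n-1}r_1)$ with $[x_{n+1}]=g^{n+1}(\omega_{n+1})$. The sum of these radii is $r_1$, so $\omega_{n+1}\in W$.

Thus $[f^n(x)]\in g^n(W)$ for all $x\in O$ and all $n$. In the affine chart $(z/t,w/t,1/t)$ of $\mathbb{P}^3$, the iterates of $f$ are therefore bounded on $O$, and $f^{n_j}\to y:=(\xi,0,0)$ on $O$. So $O$ lies in a Fatou component $U$, and $f^{n_j}\to y$ on $U$ by the identity principle. It follows that $f^{n_j}\to f^i(y)=(p^i(\xi),0,0)$ on $f^i(U)$, for every $i\geq0$. These limits are pairwise distinct because $\xi$ is not preperiodic. So the components $f^i(U)$ are pairwise distinct, and $U$ is wandering.
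\end{proof}

\begin{thebibliography}{BHKMT}

\bibitem[A]{A} M. Astorg, \emph{Dynamics of post-critically finite maps in higher dimension}, Ergodic Theory Dynam. Systems 40 (2020), 289--308; arXiv:1609.02717.

\bibitem[ABDPR]{ABDPR} M. Astorg, X. Buff, R. Dujardin, H. Peters and J. Raissy, \emph{A two-dimensional polynomial mapping with a wandering Fatou component}, Ann. of Math. 184 (2016), 263--313.

\bibitem[BHKMT]{BHKMT} W. Bergweiler, M. Haruta, H. Kriete, H.-G. Meier and N. Terglane, \emph{On the limit functions of iterates in wandering domains}, Ann. Acad. Sci. Fenn. Ser. A I Math. 18 (1993), 369--375.

\bibitem[C]{C} H. Cartan, \emph{Sur les r\'etractions d'une vari\'et\'e}, C. R. Acad. Sci. Paris S\'er. I Math. 303 (1986), 715.

\bibitem[DS]{DS} T.-C. Dinh and N. Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, in Holomorphic dynamical systems, Lecture Notes in Math. 1998, Springer, 2010.

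\bibitem[DLTW]{DLTW} T. Dupuy, A. Levy, T. Tucker and Z. Wang, \emph{PCF all the way down}, arXiv:2611.06106.

\bibitem[FR]{FR} J. E. Forn\ae ss and F. Rong, \emph{Classification of recurrent domains for holomorphic maps on complex projective spaces}, J. Geom. Anal. 24 (2014).

\bibitem[FS94]{FS94} J. E. Forn\ae ss and N. Sibony, \emph{Complex dynamics in higher dimension I}, Ast\'erisque 222 (1994), 201--231.

\bibitem[FS95]{FS95} J. E. Forn\ae ss and N. Sibony, \emph{Classification of recurrent domains for some holomorphic maps}, Math. Ann. 301 (1995), 813--820.

\bibitem[H]{H} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. 79 (1964), 109--326.

\bibitem[L]{L} V. T. Le, \emph{Periodic cycles of post-critically finite endomorphisms are either super-saddle or repelling}, arXiv:2611.35828.

\bibitem[Li]{Li} K. Lilov, \emph{Fatou theory in two dimensions}, Ph.D. thesis, University of Michigan, 2004.

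\bibitem[MR]{MR} R. Ma\~n\'e and L. F. da Rocha, \emph{Julia sets are uniformly perfect}, Proc. Amer. Math. Soc. 116 (1992), 251--257.

\bibitem[R]{R} F. Rong, \emph{The Fatou set for critically finite maps}, Proc. Amer. Math. Soc. 136 (2008), 3621--3625.

\bibitem[SZ]{SZ} R. Sun and S. Zhao, \emph{Postcritically finite endomorphisms II: algebraic core and Fatou sets}, arXiv:2610.12246.

\bibitem[U98]{U98} T. Ueda, \emph{Critical orbits of holomorphic maps on projective spaces}, J. Geom. Anal. 8 (1998), 319--334.

\bibitem[U08]{U08} T. Ueda, \emph{Holomorphic maps on projective spaces and continuations of Fatou maps}, Michigan Math. J. 56 (2008), 145--153.

\end{thebibliography}

\end{document}
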